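\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}

\def\Pr{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\M{\mathcal{M}}
\def\R{\mathcal{R}}
\def\X{\mathcal{X}}
\def\sM{\mathsf{M}}
\def\a{\mathbf{a}}
\def\b{\mathbf{b}}
\def\ff{\mathbf{f}}
\def\hh{\mathbf{h}}
\def\bs{\mathbf{s}}
\def\uu{\mathbf{u}}
\def\1{\mathbf{1}}
\def\uz{\underline{z}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\spr}{sp}

\begin{document}

\title[A complete expansion for bootstrap percolation]{A complete expansion of the threshold for two-neighbour bootstrap percolation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

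\begin{abstract}
In two-neighbour bootstrap percolation on $[n]^d$, sites are initially infected independently with probability $p$, and a site with two infected neighbours becomes infected. We prove that the critical probability $p_c$ for infecting the whole grid has a complete asymptotic expansion, for every $d\ge2$. The first three terms of $p_c^{1/(d-1)}$ are explicit multiples of $(\log n)^{-1}$, $(\log n)^{-3/2}$ and $(\log n)^{-7/4}$. The expansion continues into the critical window, in powers of $(\log n)^{-1/4}$ when $d=2$ and in powers of $1/\log\log n$ when $d\ge3$. In particular, we find the asymptotic form of the nucleation rate up to a factor $1+o(1)$ in every dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In two-neighbour bootstrap percolation, an infection spreads through a graph by occupying every vertex that has two infected neighbours. This paper concerns the density of random initial infections that is needed to fill the grid $[n]^d$. We shall show that this density has a complete asymptotic expansion for every $d\ge2$. In the plane this sharpens the theorem of Gravner, Holroyd and Morris~\cite{GHM} and its successors, and for $d\ge3$ it solves Problem~1 of~\cite{GHM} in a strong form.

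The model goes back to Chalupa, Leath and Reich~\cite{CLR}. The \emph{closure} $[A]$ of a set $A\subset\ZZ^d$ is the smallest set containing $A$ such that no site outside it has two neighbours in it. Under $\Pr_p$, each site belongs to $A$ independently with probability $p$. A box $S$ is \emph{internally spanned} if $[A\cap S]=S$. We write $I(S)$ for the probability of this event, and set
$$p_c([n]^d,2)\;:=\;\inf\big\{p\,:\,I([n]^d)\ge1/2\big\}.$$

Aizenman and Lebowitz~\cite{AL} found the order of magnitude of $p_c$. Holroyd~\cite{Hol} for $d=2$, and Balogh, Bollob\'as and Morris~\cite{BBM} for general $d$ (see also~\cite{BBDM}), proved that
\begin{equation}\label{first}
p_c([n]^d,2)^{1/(d-1)}\;=\;\frac{\lambda_1+o(1)}{\log n},
\end{equation}
with $\lambda_1$ as in~\eqref{lambdas} below. In the plane, Gravner and Holroyd~\cite{GH1} showed that the second term is at most $-c(\log n)^{-3/2}$. Gravner, Holroyd and Morris~\cite{GHM} matched this up to a factor $(\log\log n)^3$, which Hartarsky and Morris~\cite{HM} later removed. Hartarsky and Teixeira~\cite{HT} found the constant in the second term for the Frob\"ose model, and stated the corresponding result for the two-neighbour model, proving one of the two bounds in detail; see~\cite{HMT} for the modified model. For $d\ge3$, Uzzell~\cite{Uzz} extended the upper bound of~\cite{GH1}, and we know of no published lower bound beyond~\eqref{first}.

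To state our results we need some constants. For $z>0$, define $r=r(z)\in(0,1)$ and $g(z)$ by
$$e^z=r+r^{-1}-1\qquad\text{and}\qquad g(z)=\log\frac{1-r+r^2}{1-r}.$$
This is a parametrization of the function $g$ of~\cite{Hol}. The \emph{matching polynomial} of a graph on $v$ vertices is the sum of $(-1)^{|M|}x^{v-2|M|}$ over its matchings $M$. Let $\sM_j$ be the matching polynomial of the complete $j$-partite graph $K_{2,\ldots,2}$ (so $\sM_0=1$ and $\sM_1=x^2$), let $\xi$ be the largest root of $\sM_d$, and put
$$\chi=\frac{\xi\big(\sM_{d-1}(\xi)-2\sM_{d-2}(\xi)\big)}{\sM_d'(\xi)},\qquad h(s)=\xi\, s^{(d-2)/2}\,\frac{r\sqrt{2+r}}{1-r^2},\quad\text{where }r=r(s^{d-1}).$$
We shall see that $\chi>0$. Finally, set
\begin{equation}\label{lambdas}
\lambda_1=\int_0^\infty g(s^{d-1})\,ds,\quad \lambda_2=\int_0^\infty h(s)\,ds,\quad \lambda_3=(d-1)\int_0^\infty s^{d-2}\sqrt{\frac{\chi\, g''(s^{d-1})}{2h(s)}}\,ds.
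\end{equation}

\begin{thm}\label{main}
Let $d\ge2$, and define $E(n)$ by
$$p_c([n]^d,2)^{1/(d-1)}\;=\;\frac{\lambda_1}{\log n}-\frac{\lambda_1^{1/2}\lambda_2}{(\log n)^{3/2}}+\frac{\lambda_1^{3/4}\lambda_3}{(\log n)^{7/4}}+\frac{E(n)}{(\log n)^2}.$$
There exist a constant $\gamma$ and polynomials $P_0,P_1,\ldots$, depending only on $d$ and with $\deg P_0\le1$, such that $E(n)$ has the asymptotic expansion
$$E(n)\;\sim\;\begin{cases}\displaystyle\sum_{j\ge0}\frac{P_j(\log\log n)}{(\log n)^{j/4}}&\text{if }d=2,\\[3ex] \displaystyle\gamma\log\log n+\sum_{j\ge0}\frac{P_j(\log\log\log n)}{(\log\log n)^{j}}&\text{if }d\ge3.\end{cases}$$
\end{thm}

Here an expansion means that truncating after the term $j=K$ leaves an error $o((\log n)^{-K/4})$, respectively $o((\log\log n)^{-K})$. We deduce Theorem~\ref{main} from a description of the percolation probability itself.

\begin{thm}\label{rate}
Let $d\ge2$. There is a function $\rho(p)$ such that, for every $K$,
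$$I([n]^d)\;=\;1-\exp\big(-n^d\rho(p)\big)+O_K(p^K)$$
as $p\to0$, uniformly while $p^{1/(d-1)}\log n$ stays in a compact subset of $(0,\infty)$. Moreover,
$$-\frac1d\log\rho(p)\;=\;\frac{\lambda_1}{p^{1/(d-1)}}-\frac{\lambda_2}{p^{1/(2d-2)}}+\frac{\lambda_3}{p^{1/(4d-4)}}+E'(p),$$
where $E'(p)$ has an expansion of the form given in Theorem~\ref{main}, with $1/p$ in place of $\log n$.
\end{thm}

Thus $\rho(p)$ is asymptotic to $cp^{\gamma_1}(\log\frac1p)^{\gamma_2}$ times an explicit exponential, and all the terms with $j\ge1$ in Theorem~\ref{main} are smaller than the critical window. We prove that $\gamma$ and the $P_j$ exist, but we do not evaluate them.

For $d=2$ we have $\xi^2=2+\sqrt2$, $\chi=1/4$, $\lambda_1=\pi^2/18$, $\lambda_2\approx3.527$ and $\lambda_3\approx1.376$. The value $7.0545$, given for the second constant in the version of~\cite{HT} that we consulted, is twice our $\lambda_2$. We do not use that formula, and offer the following check on our normalization. A side of length $z/p$, with $z$ large, becomes blocked at rate $e^{-2z}$ and unblocked at rate $2p$, and $\sqrt p\,h(z)$ is asymptotic to $\xi$ times the geometric mean of these rates. The same rule, with the rates $e^{-z}$ and $p$, reproduces the large-$z$ behaviour of the Frob\"ose function in~\cite{HT}.

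The proof does not use hierarchies. We consider a box that absorbs at most $k$ infections at a time, and show that its probability of growing for ever satisfies an exact linear recursion. We solve this recursion to all orders by a WKB expansion about a harmonic oscillator, and prove that the true solution is close to a multiple of the formal one. The formal solution breaks down for very small and for very large boxes. In both places we show that the missing factor is well approximated by polynomials of moderate degree, and Markov's inequality for polynomials then forces it to have an expansion.

Several ideas are borrowed. Growth from a single box was studied in~\cite{GH2}. The strategy of reducing to a local model of bounded range, the idea of recording which sides are blocked, and the eigenvalue $\sqrt{2+\sqrt2}$ come from~\cite{HT} (see also~\cite{HMT}). That paper also obtains a priori bounds by using the first-order threshold as a black box, as we do in Lemma~\ref{merge}. Proving stretched exponential asymptotics for a recursion by means of sub- and supersolutions is in the spirit of~\cite{EFW}.

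We close this section with some notation. Put $q=-\log(1-p)$ and $\ell=q^{-1/(d-1)}$. Distances are in the $\ell_1$ norm. For a box $S$ with side lengths $\a=(a_1,\ldots,a_d)$, let
$$\phi(S)=a_1+\dots+a_d-d+2,\qquad z_i=q\prod_{j\ne i}a_j,\qquad \uz=\min\{1,z_{\min}\},\qquad \hat z=\min\{1,q\phi^{d-1}\},$$
where $z_{\min}=\min_iz_i$. We identify translation-invariant functions of $S$ with functions of $\a$, and write $S\vee S'$ for the smallest box containing $S$ and $S'$. The constants $C,c>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $d$ unless a subscript indicates otherwise. It will be important that they do not depend on the large parameters $K$, $k$ and $J$. We always take $q$ to be small in terms of all of these.

The recursion is derived in Section~\ref{recsec}, normalized in Sections~\ref{costsec} and~\ref{syssec}, and solved in Sections~\ref{wkbsec} and~\ref{growsec}. In Section~\ref{seedsec} we return to the unrestricted process. Section~\ref{proofsec} completes the proofs, and Section~\ref{Qsec} lists some problems.

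\section{An exact recursion}\label{recsec}

We begin with some standard facts (see~\cite{AL,BBM,Hol}). The closure of a finite set is a union of internally spanned boxes at mutual distance at least $3$. If two boxes are within distance $2$, then $[S\cup S']=S\vee S'$ and $\phi(S\vee S')\le\phi(S)+\phi(S')$. Building the closure by such merges gives the following lemma.

\begin{lemma}\label{basic}
The smallest set that internally spans a box $S$ has $\lceil\phi(S)/2\rceil$ elements, and hence $I(S)\le(C\uz)^{\phi(S)/2}$. If $S$ is internally spanned and $2\le l\le\phi(S)$, then $S$ contains an internally spanned box with $l\le\phi\le2l$.
\end{lemma}

In particular, for each $\delta>0$ there is $c_\delta>0$ such that
\begin{equation}\label{ALbound}
I(S)\le|S|e^{-c_\delta\ell}\qquad\text{if }\phi(S)\ge\delta\ell.
\end{equation}

Fix $k\ge1$. A \emph{move} replaces a box $S$ by $[S\cup X]$, where $X\subset A\setminus S$, $|X|\le k$, and $[S\cup X]$ is a box. Write $S\to R$ if $R$ can be reached from $S$ by moves. This event depends only on $A\cap R\setminus S$. By repeating the same moves we see that
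\begin{equation}\label{mono}
S\to R\ \text{ and }\ S\subset S'\qquad\text{imply}\qquad S'\to R\vee S'.
\end{equation}
Say that $S$ \emph{grows} if it can reach arbitrarily large boxes, and let $H(S)$ be the probability of this. Let $\G(S,\b)$ be the sum of $\Pr_p(S\to R)$ over the boxes $R$ with side lengths $\b$.

Let $\Sigma$ be the set of the $2d$ sides of a box, and write $i\sim j$ if the sides $i$ and $j$ are not parallel. This makes $\Sigma$ a copy of $K_{2,\ldots,2}$. Each side inherits the index of the axis perpendicular to it. Put $U_i=e^{-z_i}$ and $u_i=1-U_i$, and for $i\sim j$ put $w_{ij}=1-e^{-z_i/a_j}$. By Lemma~8 of~\cite{Hol},
\begin{equation}\label{cross}
\Pr_p\big(\text{side $i$ can be moved out by exactly $l$ layers}\big)\;\ge\;u_ie^{-lg(z_i)}.
\end{equation}

Suppose now that $a_{\min}\ge10k$. A \emph{trigger} is a minimal non-empty set $X\subset\ZZ^d\setminus S$ such that $|X|\le k$ and $[S\cup X]$ is a box. By minimality, $[X]$ is a single box within distance $2$ of $S$, and $\phi([X])\le2k$. A trigger that extends only one side is a single site in the \emph{buffer} of that side, by which we mean the two layers next to it. We call the other triggers \emph{edge triggers}. They avoid the buffers, and lie within distance $O_k(1)$ of a face of codimension two. Those of size one are the sites diagonally adjacent to such a face.

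For a family $\X$ of triggers put $S_\X=[S\cup\bigcup\X]$, and define
$$Lf(S)\;=\;\sum_\X(-1)^{|\X|}p^{|\bigcup\X|}f(S_\X),$$
where the sum is over all families, including the empty one. For $\sigma\subset\Sigma$, a \emph{$\sigma$-trigger} is a trigger of size one that extends only sides in $\sigma$. Define $L_\sigma$ in the same way as $L$, using only $\sigma$-triggers. Note that $L_\sigma$ does not depend on $k$.

\begin{lemma}\label{rec}
We have $LH=0$, and $L\G(\cdot,\b)$ is the indicator function of $\b$. Moreover, $L_\sigma H(S)$ is the probability that $S$ grows and no $\sigma$-trigger is contained in $A$.
\end{lemma}

\begin{proof}
On the event $\bigcup\X\subset A$, the box $S$ grows if and only if $S_\X$ does, by~\eqref{mono}. The latter event depends only on $A\setminus S_\X$, so $p^{|\bigcup\X|}H(S_\X)$ is the probability that $\bigcup\X\subset A$ and $S$ grows. Inclusion--exclusion now gives the formula for $L_\sigma H$. It also shows that $LH(S)$ is the probability that $S$ grows although $A$ contains no trigger, which is zero. In the same way, $L$ applied to $\Pr_p(\,\cdot\to R)$ gives the probability that $S\to R$ although $A\cap R$ contains no trigger. This is $1$ if $S=R$, and $0$ otherwise.
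\end{proof}

Let $x_i$ be the operator that increases $a_i$ by one. We write a difference operator as a polynomial in $x_1,\ldots,x_d$ whose coefficients are evaluated before shifting. \emph{Juxtaposition denotes the commutative product of such polynomials, and $\circ$ denotes composition.} Suppose that a family of edge triggers extends side $i$ by $e$ layers. Summing over the subsets of the buffer of that side produces the factor $\Gamma_i(e)=x_i^e-u_ix_i^{\max\{e,1\}}-u_iU_ix_i^{\max\{e,2\}}$. Explicitly,
$$D_i:=\Gamma_i(0)=1-u_ix_i-u_iU_ix_i^2,\qquad\Gamma_i(1)=U_ix_iD_i+u_iU_i^2x_i^3,\qquad\Gamma_i(e)=U_i^2x_i^e\quad(e\ge2).$$
Therefore
\begin{equation}\label{symbols}
L=\sum_\X(-1)^{|\X|}p^{|\bigcup\X|}\prod_{i\in\Sigma}\Gamma_i(e_i(\X)),\qquad L_\sigma=\sum_E\prod_{ij\in E}(-w_{ij})\prod_{i\in\bigcup E}\Gamma_i(1)\prod_{i\in\sigma\setminus\bigcup E}D_i.
\end{equation}
Here $\X$ runs over families of edge triggers, $e_i(\X)$ is the number of layers that $\X$ adds on side $i$, and $E$ runs over sets of edges of the graph induced on $\sigma$.

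\section{The cost of growth}\label{costsec}

In this section we construct a weight $\Phi$ that captures the exponential behaviour of $H$. We shall use the identities
\begin{equation}\label{gid}
\begin{gathered}
(1-e^{-z})e^{g}=1-r,\qquad e^{-z}e^g=\frac r{1-r},\\
g'=-\frac{r^2(2-r)}{(1-r)^2(1+r)},\qquad g''=\frac{r^2(4-r+r^2)(1-r+r^2)}{(1-r)^4(1+r)^3}.
\end{gathered}
\end{equation}
Near $z=0$, the functions $(1-r)/\sqrt z$ and $g+\frac12\log z$ are analytic in $\sqrt z$, with values $1$ and $0$ at the origin. Near $z=\infty$, $r$ is analytic in $e^{-z}$, and $g\sim r^2\sim e^{-2z}$.

Given $\a$, let $t$ be the arithmetic mean of the $a_i$, let $z=qt^{d-1}$ and $r=r(z)$, and put
\begin{gather*}
N=\frac{(1-r)^2}{qt^{d-2}},\qquad\nu=\frac Nt,\qquad\Lambda=r^2N,\qquad\eps=\Lambda^{-1/8},\\
m=\frac r{\sqrt N}=r^2\eps^4,\qquad\omega=m\eps^2,\qquad y=\frac{\a-t\1}N,\qquad Y=\frac y{\eps^3}.
\end{gather*}
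Thus $r\asymp e^{-z}$, $N\asymp t/(1+z)$ and $1/N=m\eps^4$. Informally, the coefficients of $L$ vary on the scale $N$, a growing box changes direction at rate $m$, and its rescaled shape $Y$ relaxes at rate $\omega$.

Let $G(t)=\int_0^tg(qs^{d-1})\,ds$, and let $\bar t$ be the geometric mean of the $a_i$. Put $j(s)=|\{i:a_i\le s\}|$ and $Z(s)=qs^{-1}\prod_i\max\{a_i,s\}$, and define
$$W(\a)=dG(\infty)-\int_0^\infty j(s)g(Z(s))\,ds,\qquad F_1(\a)=dG(\bar t)+\sum_{i=1}^d\int_{\bar t}^{a_i}g(q\bar t^{\,d}/s)\,ds.$$
Both functions equal $dG(t)$ on cubes. The integral in $W$ is the cost, in the sense of~\cite{Hol,BBM}, of growing from $\a$ to infinity by always extending the shortest sides.

\begin{lemma}\label{Wlem}
We have $0\le\partial_iW\le g(z_i)$ and $W\ge dG(\bar t)$. If all coordinates of $\a$ and $\b$ are at least $s$, then
$$W(\a+\b)\;\le\;W(\a)+W(\b)-d\big(2G(s)-G(2s)\big).$$
\end{lemma}

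\begin{proof}
Put $w(z)=-zg'(z)$, so that $zw'\le w$ by the convexity of $g$. We have
$$\partial_iW=g(Z(a_i))+\frac1{a_i}\int_0^{a_i}j(s)w(Z(s))\,ds,$$
which is positive and continuous. The function $Z_i(s)=sZ(s)/a_i\le Z(s)$ increases from $z_i$ to $Z(a_i)$ on $[0,a_i]$, with derivative $jZ/a_i$. Hence
\begin{equation}\label{slackW}
g(z_i)-\partial_iW=\int_0^{a_i}\big(g'(Z)-g'(Z_i)\big)Z_i'\,ds\;\ge\;0.
\end{equation}
The largest face of a box is at least as large as a face of the cube of equal volume. So the cost per unit of added volume is at most that for a cube, which gives $W\ge dG(\bar t)$.

Where the $a_i$ are distinct, $\partial_i^2W=a_i^{-2}\int_0^{a_i}j\,(Zw'(Z)-w(Z))\,ds\le0$. If $a_l>a_i$, then
$$a_ia_l\,\partial_l\partial_iW=-a_iw(Z(a_i))+\int_{a_{\min}}^{a_i}jZw'(Z)\,ds\;\le\;0,$$
because $(sw(Z))'=w+(j-1)Zw'\ge jZw'$. Thus $\nabla W$ decreases in every coordinate, and therefore so does $W(\a+\b)-W(\a)-W(\b)$. Now compare with $\a=\b=s\1$.
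\end{proof}

Let $\theta\in(0,1/2)$ be a small constant, to be chosen in Lemma~\ref{merge}, and put
$$F=(1-\theta)W+\theta F_1,\qquad V_i=g(z_i)-\partial_iF,\qquad\spr(\a)=qa_{\max}^{d-1}-z_{\min}.$$

\begin{lemma}\label{Flem}
The following hold if $C_0$ is a sufficiently large constant.
\begin{enumerate}
\item[$(a)$] $V_i\ge0$ everywhere, and $V_i\ge cr^2\min\{1,|y|^2\}$ if $\spr(\a)\le C_0+1$. If $|y|\le c$, then $V_i=O(r^2|y|^2)$ and $\nabla V_i=O(1/N)$.
\item[$(b)$] $F\ge dG(\bar t)$ everywhere, and $F\ge dG(\infty)+c\Lambda$ if $\spr(\a)>C_0$.
\item[$(c)$] $e^F\le q^{-C}\big(C\hat z^{\theta-1}\uz^{-\theta}\big)^{\phi/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v=q\bar t^{\,d}$ and $\bar z=v/\bar t$. Since $\sum_j\log(a_j/\bar t)=0$, we have
\begin{align*}
g(z_i)-\partial_iF_1&=z_i\sum_j\int_{\bar t}^{a_j}\big(g'(\bar z)-g'(v/s)\big)\frac{ds}s,\\
F_1-dG(\bar t)&=\sum_j\int_{\bar t}^{a_j}\big(sg(v/s)-\bar tg(\bar z)\big)\frac{ds}s.
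\end{align*}
Every term in both sums is non-negative. Let $\beta=(\bar z-z_{\min})/\uz$. Keeping only the term with $a_j=a_{\max}$ in the first sum, and using~\eqref{gid}, we obtain $V_i\ge ce^{-2z_{\min}}\min\{1,\beta^2\}$. When $\spr(\a)$ is bounded we have $z-z_{\min}=O(1)$ and $\beta\ge\max\{1,z_{\min}\}(a_{\max}/t-1)\ge c|y|$. This proves the lower bounds in $(a)$. The upper bounds follow from the same formula,~\eqref{slackW} and~\eqref{gid}.

If $\spr(\a)>C_0$, then $(\bar z/z_{\min})^d=qa_{\max}^{d-1}/z_{\min}\ge1+C_0/z_{\min}$, and so $\beta\ge C_0^{1/d}-1$. The second sum is then at least $c\Theta$, with $c$ independent of $C_0$, where $\Theta=a_{\max}e^{-2z_{\min}}/(1+z_{\min})\ge c\Lambda$. On the other hand,
$$G(\infty)-G(\bar t)\;\le\;\frac{C\max\{\bar t,\ell\}e^{-2\bar z}}{1+\bar z}\;\le\;C\Theta\, e^{-2(\bar z-z_{\min})}\max\big\{z_{\min}/\bar z,\,C_0^{-1/(d-1)}\big\},$$
which is $o(\Theta)$ as $C_0\to\infty$. This proves $(b)$.

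For $(c)$, integrate $\partial_iF_1\le g(z_i)$ along the segment from $0$ to $\a$ to get $F_1\le dt\log(C\uz^{-1/2})$. Also $W\le dG(a_{\max})-d(a_{\max}-t)g(qa_{\max}^{d-1})\le dt\log(C\hat z^{-1/2})$. Finally, $dt=\phi+d-2$.
\end{proof}

We need three facts about the matching polynomial $\sM(\cdot)$ of a graph (see~\cite{HL} and~\cite[Chapter~6]{God}). The largest root for a connected graph is simple. It exceeds every root for every proper induced subgraph. And $\sM(B-v)\sM(B-v')\ge\sM(B)\sM(B-v-v')$ on the real line, for any two vertices $v,v'$ of a graph $B$. Let $\sM_\sigma$ be the value at $\xi$ for the graph induced on $\sigma\subset\Sigma$. Then $\sM_\Sigma=0$, $\sM_\sigma>0$ for $\sigma\ne\Sigma$, and
\begin{equation}\label{match}
\xi\sM_\sigma=\sM_{\sigma+i}+\sum_{j\in\sigma,\ j\sim i}\sM_{\sigma-j}\qquad(i\notin\sigma).
\end{equation}
To see that $\chi>0$, let $b_j$ be the value at $\xi$ for the $(d-2)$-partite graph $K_{2,\ldots,2}$ joined to $j$ independent vertices. Then $b_0,b_1,b_2$ and $b_3-2b_1=\sM_{\Sigma-i}$ are positive, $b_1^2\ge b_0b_2$, and $b_2^2\ge b_1b_3$. Hence $b_2/b_0\ge b_3/b_1>2$, as required.

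Now define
$$\mu_0=\frac{\xi\sqrt{2+r}}{1+r},\qquad\hat V=\frac{(1-r)^4g''(z)}{2r^2},\qquad\mu_2=-(d-1)\sqrt{\chi\hat V/\mu_0}.$$
These are analytic and non-zero for $r\in[0,1]$. Put $\mu=\mu_0m+\mu_2\omega$ and
$$\Phi(\a)=\exp\Big(F(\a)-d\int_0^t\mu\Big),\qquad\Phi_\infty=\exp\Big(d\big(\lambda_1\ell-\lambda_2\ell^{1/2}+\lambda_3\ell^{1/4}\big)\Big).$$
The substitution $t=s\ell$ shows that $\Phi(t\1)\to\Phi_\infty$ as $t\to\infty$. The function $\mu$ is negative only where $\Lambda=O(1)$, so its negative part has bounded integral.

Put $\Lambda_0=t_-=\lceil\log\log\log(1/q)\rceil$, let $t_+$ be the largest $t$ with $\Lambda=\Lambda_0$, and let
$$\D=\big\{\a\in\ZZ^d\,:\,a_{\min}\ge t_-,\ t\le t_+,\ \spr(\a)\le C_0\big\}.$$
On $\D$ we have $\Lambda a_{\min}/t\to\infty$ uniformly, $U_i\asymp r$, and $qt^{d-2}\le q^c$. By Lemma~\ref{Flem}$(b)$,
\begin{equation}\label{outside}
\Phi\ge ce^{c\Lambda}\Phi_\infty\ \text{ if }\spr(\a)>C_0,\qquad\text{and}\qquad\Phi\ge e^{-C\Lambda_0}\Phi_\infty\ \text{ if }t\ge t_+.
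\end{equation}

\section{A first-order system}\label{syssec}

We next rewrite the recursion as a system for the functions $L_\sigma H$, whose coefficients are non-negative up to small errors.

Call a function of $(\a,q)$ \emph{regular} if, for small $\eps$ and $y$, it is given by a function of $(r,\nu,\eps^4,y)$ that is analytic near $[0,1]^2\times\{0\}$, and that does not involve $\nu$ when $d=2$. Since
$$z_i=z+\frac{(1-r)^2}{\nu}\Big(\prod_{j\ne i}(1+\nu y_j)-1\Big),$$
the functions $(U_i/r)^{\pm1}$, $(u_i/(1-r)^2)^{\pm1/2}$, $r(z_i)$ and $(g(z_i)-g(z))/r^2$ are regular. The operator $N\partial_t$ sends the logarithms of $r$, $1-r$, $N$ and $\nu$ to analytic functions of $(r,\nu)$, so $N\partial_i$ preserves regularity.

For a monomial $\vartheta$ in $r$ and $\eps^4$, let $\vartheta_*$ be the result of replacing $\eps^4$ by $\eps^4(t/a_{\min})^{1/2}$. For example, $N_*=Na_{\min}/t$. Let $\R(\vartheta)$ be the set of polynomials $\sum_ec_ex^e$ of bounded degree such that each $\hat c_e=c_e\prod_iu_i^{-e_i/2}$ has the following two properties:
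\begin{itemize}
\item $\hat c_e$ is holomorphic and $O(\vartheta_*)$ on the polydisc of radius $cN_*$ about each point of $\D$;
\item $\hat c_e/\vartheta$ is regular.
\end{itemize}
These classes multiply in the obvious way. Translating the coefficients by a bounded vector changes a member of $\R(\vartheta)$ by a member of $\R(\vartheta/N)$. We have $D_i\in\R(1)$ and $\Gamma_i(e)\in x_i^e\R(r)$ for $e\ge1$, and $w_{ij}$ times a monomial of degree at most two in $x_i,x_j$ lies in $\R(1/N)$. Since $V_i\ge0$ and $e^{2g(z_i)}\le C/u_i$, if $B\in\R(\vartheta)$ then the operator $\Phi^{-1}\circ B\circ\Phi$ has absolute row sums $O(\vartheta_*)$ on $\D$. For $i\sim j$, put
$$\pi_{ij}=w_{ij}u_iu_jU_i^2U_j^2x_i^3x_j^3,\qquad\kappa_{ij}=\pi_{ij}+w_{ij}U_j^2x_j^2(1+u_jx_j)(u_ix_i+2u_iU_ix_i^2).$$
Then $\pi_{ij}\in\R(r^2m^2)$, and $\kappa_{ij}\in\R(m^2)$ has non-negative coefficients.

\begin{lemma}\label{algebra}
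If $i\notin\sigma$, there are $E_\tau\in\R(N^{-1/2}m^{|\sigma|+1-|\tau|})$, independent of $k$, such that
\begin{equation}\label{step}
D_i\circ L_\sigma\;=\;L_{\sigma+i}+\sum_{j\in\sigma,\ j\sim i}\kappa_{ij}\circ L_{\sigma-j}+\sum_{\tau\subsetneq\sigma+i}E_\tau\circ L_\tau.
\end{equation}
Moreover $L=L_\Sigma+\sum_{\tau\ne\Sigma}E'_\tau\circ L_\tau+E''$, where the coefficients of $E''$ are smaller than any prescribed power of $q$, and $E'_\tau\in\R(N^{-1}m^{2d-|\tau|})$ with constants depending on $k$ and on that power.
\end{lemma}

\begin{proof}
Write $D^\tau=\prod_{j\in\tau}D_j$, and let $\M_\sigma(\vartheta)=\sum_{\tau\subsetneq\sigma}\R(\vartheta m^{-|\tau|})D^\tau$. If $i\sim j$, then increasing $a_i$ by $s$ increases $u_j$ by $v=U_j(1-(1-w_{ij})^s)$. It therefore changes $D_j$ by
\begin{equation}\label{shiftD}
\begin{aligned}
&-vx_jD_j-vU_jx_j^2(1+u_jx_j)+v^2x_j^2\\
&\qquad\in\;-sw_{ij}U_j^2x_j^2(1+u_jx_j)+\R(r/N)D_j+\R(mr/N).
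\end{aligned}
\end{equation}
In particular, this change lies both in $\R(m)$ and in $\R(m)D_j+\R(m^2)$.

Let $\Pi_\sigma$ be the sum, over the matchings in $\sigma$, of the product of $-\pi_{jl}$ over the edges $jl$ of the matching and $D_j$ over the uncovered sides $j$. In~\eqref{symbols}, a set $E$ that covers $b$ sides contributes a coefficient in $\R(r^bN^{-|E|})=\R(m^bN^{b/2-|E|})$. Here $b<2|E|$ unless $E$ is a matching. Also $w_{jl}\Gamma_j(1)\Gamma_l(1)-\pi_{jl}\in\R(m^2)D_j+\R(m^2)D_l$. Hence
$$L_\sigma-\Pi_\sigma\in\M_\sigma(N^{-1/2}m^{|\sigma|}).$$

We now work modulo $\M_{\sigma+i}(N^{-1/2}m^{|\sigma|+1})$. Writing $B^{(s)}$ for $B$ with $a_i$ increased by $s$, we have
$$D_i\circ B=D_iB-u_ix_i(B^{(1)}-B)-u_iU_ix_i^2(B^{(2)}-B).$$
By~\eqref{shiftD}, this vanishes for $B=L_\sigma-\Pi_\sigma$. For $B=\Pi_\sigma$, the first term is $\Pi_{\sigma+i}+\sum_j\pi_{ij}\Pi_{\sigma-j}$. In the other two terms we may ignore changes to the factors $\pi_{jl}$, and products of two changes. Since $\partial\Pi_\sigma/\partial D_j=\Pi_{\sigma-j}$, what remains is $\sum_j(\kappa_{ij}-\pi_{ij})\Pi_{\sigma-j}$. Finally, $\Pi_{\sigma+i}\equiv L_{\sigma+i}$ and $\kappa_{ij}\Pi_{\sigma-j}\equiv\kappa_{ij}\circ L_{\sigma-j}$.

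To put the error in the stated form, observe that $BD^\tau-B\circ L_\tau\in\M_\tau(\vartheta)$ whenever $B\in\R(\vartheta m^{-|\tau|})$. By induction on $|\tau|$, the products $BD^\tau$ in the definition of $\M_\sigma(\vartheta)$ may therefore be replaced by compositions $B\circ L_\tau$. This proves~\eqref{step}.

The operator $L-L_\Sigma$ comes from the families that contain a trigger with more than one site. Edge triggers use $O_k(t^{d-2})$ sites in all, and each site lies in $O_k(1)$ triggers. So the families on $l$ sites have total weight at most $(C_kqt^{d-2})^l$, and we put those with $l$ larger than a suitable constant into $E''$.

Split each remaining family into clusters, connected by intersection. A cluster on $l$ sites extends some pair of sides $i\sim j$, extends at most $d$ sides, and adds at most $2l$ layers. The number of its positions is a product of factors $a_e-\text{const}$, over some of the axes $e\ne i,j$. By inclusion--exclusion, the number of ways of placing several clusters disjointly is a polynomial of no larger degree in each variable than the product of these counts. Since $p/u_e\in\R(N^{1-d})$, a cluster with $l\ge2$ contributes a factor $N^{-d}$. A cluster with $l=1$ contributes $N^{-1}$ and extends two sides. Hence a family that extends $b$ sides gives a coefficient in $\R(r^bN^{-b/2-1})$. The sum lies in $\M_\Sigma(N^{-1}m^{2d})$, and we convert it as before.
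\end{proof}

A \emph{label} is a pair $(\sigma,i)$ with $i\in\Sigma\setminus\sigma$. The \emph{vector} of a function $f$ is
$$\ff(\a,\sigma,i)=\frac{L_\sigma f(\a)}{\sM_\sigma\,\big(m_*\sqrt{2+r}\big)^{|\sigma|}\,\Phi(\a)},$$
which does not depend on $i$. We use~\eqref{step} as the equation for the label $(\sigma,i)$. In the term $(1-D_i)\circ L_\sigma f$ we keep this label, and every other $L_\tau f$ is written as an average over the labels $(\tau,\cdot)$. We eliminate $L_\Sigma$ by the second part of Lemma~\ref{algebra}. The result is
\begin{equation}\label{system}
\ff=\A\ff+\E\ff+\bs\qquad\text{on }\D,
\end{equation}
where $\E$ collects the terms $E_\tau$, $E'_\tau$ and $E''$, and $|\bs|\le Cm^{1-2d}|Lf|/\Phi$. The matrix $\A$ is non-negative. Both matrices move $\a$ by bounded non-negative vectors, and in each row the entries that do not move $\a$ have absolute sum $o(1)$. We write $|\E|$ for the entrywise absolute value of $\E$.

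\begin{lemma}\label{rows}
On $\D$ we have $|\E|\1\le Cr/N_*$ and
\begin{equation}\label{rowsum}
(\A+|\E|)\1\;\le\;1+C\omega-cr^2\min\{1,|y|^2\}.
\end{equation}
If $|y|\le c$, then at the label $(\sigma,i)$,
\begin{equation}\label{rowfine}
\A\1=1-(1+r)(V_i+\mu_2\omega)+O\big(r^2|y|^3+m|y|+1/N\big).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{algebra}. Its constant does not depend on $k$, since the terms $E'_\tau$ contribute $O_k(m_*/N_*)=o(r/N_*)$.

Let $|y|\le c$ and $r_i=r(z_i)$. By~\eqref{gid}, the term $1-D_i$ contributes
$$(1-r_i)e^{-V_i-\mu}+r_ie^{-2V_i-2\mu}+O(1/N)$$
to the row sum. At $y=0$, substituting $x_i=x_j=e^{g(z)}$ in $\kappa_{ij}$ gives
$$\frac{w_{ij}r^2}{(1-r)^2}\big(r^2+(2-r)(1+r)\big)=(2+r)m^2\big(1+O(1/N)\big).$$
So, by~\eqref{match}, the other terms of $\A$ contribute $\xi m\sqrt{2+r}\,(1+O(|y|+m))$. As $\xi\sqrt{2+r}=(1+r)\mu_0$, we obtain~\eqref{rowfine}. This implies~\eqref{rowsum}, because $r^2|y|^2=\omega|Y|^2$ and $m|y|=\eps\omega|Y|$.

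If $|y|\ge c$, then $1-D_i$ contributes at most $1-cr^2$, by Lemma~\ref{Flem}$(a)$. Everything else contributes $O(m_*)=o(r^2)$.
\end{proof}

\section{An approximate solution}\label{wkbsec}

Near the diagonal it is convenient to replace $F$ by the analytic function
$$F_0=dG(t)+\frac{2-r}{2(1+r)}\,\Lambda|y|^2=dG(t)-\frac{zg'(z)}{2t}\,|\a-t\1|^2,$$
where $|\cdot|$ is the Euclidean norm. The function $(g(z_i)-\partial_iF_0)/r^2$ is regular. Taylor expansion, using $\sum_iy_i=0$, gives
\begin{equation}\label{F0}
g(z_i)-\partial_iF_0=r^2\big(\hat V_i(y)+O(|y|^3)\big),\qquad\frac1d\sum_{i=1}^d\hat V_i(y)=\hat V|y|^2,
\end{equation}
for certain quadratic forms $\hat V_i$. By Lemma~\ref{Flem}$(a)$ it follows that $F-F_0=O(\Lambda|y|^3)=O(\eps|Y|^3)$. On the hyperplane $\sum_iY_i=0$, put
$$\HH=-\frac\chi{\mu_0}\Delta+\hat V|Y|^2+\mu_2,\qquad\varphi=e^{-\Omega|Y|^2/2},\qquad\Omega=\sqrt{\mu_0\hat V/\chi}.$$
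Our choice of $\mu_2$ ensures that $\HH\varphi=0$. Fix a smooth function $\Upsilon$, with values in $[0,1]$, that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\begin{lemma}\label{wkb}
For each $J\ge10$ there exist analytic functions $\mu_4,\mu_6,\ldots,\mu_{2J}$ of $(r,\nu)\in[0,1]^2$, and a polynomial $P(\eps,Y)$ with such functions as coefficients and with $P(0,Y)=P(\eps,0)=1$, for which the following holds. Put
$$\Psi(t)=\exp\Big(-d\int_\ell^tm\sum_{j\ge4}\mu_j\eps^j\Big),\qquad\tilde H=e^{F_0-F}\,\Phi\,\Psi\,P\varphi\,\Upsilon(\eps|Y|^4).$$
Then $L\tilde H=O_{k,J}(\eps^Jm^{2d}\Phi\Psi)$ on $\D$, and the vector of $\tilde H$ is $\Psi\uu$, where $\uu=(1+o(1))\varphi+o(\eps^2)$. The function $\mu_4$ does not depend on $k$ or $J$, and none of the functions involves $\nu$ if $d=2$.
\end{lemma}

\begin{proof}
Treat $(r,\nu,\eps,Y)$ as independent variables. Then $\partial_i=m(\eps\nabla_i+\eps^4\partial/d)$, where $\nabla$ is the gradient in the hyperplane and $\partial=N\partial_t$ is an analytic vector field. The shift $x_i$ is the time-one flow of $\partial_i$. Let $\F$ be the class of smooth functions that are supported where $\eps|Y|^4$ is bounded, that decrease rapidly in $Y$ together with all their derivatives, and whose Taylor coefficients in $\eps$ are $\varphi$ times polynomials in $Y$ with analytic coefficients.

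Take any analytic $\mu_j$, and conjugate all operators by $e^{F_0-F}\Phi\Psi$. A member of $\R(\vartheta)$ becomes $\vartheta$ times an operator that preserves $\F$. The operator $D_i$ becomes
$$1-(1-r_i)e^{-v_1}x_i-r_ie^{-v_2}x_i^2,$$
where $v_s$ is the integral of $g(z_i)-\partial_iF_0+m\sum_{j\ge0}\mu_j\eps^j$ along a step of length $s$. This is $m$ times an operator that preserves $\F$, and as series in $\eps$,
$$m^{-1}D_i=(1+r)\big(\mu_0-\eps\nabla_i+\eps^2(\mu_2+\hat V_i(Y))\big)+O(\eps^3),\qquad m^{-2}\kappa_{ij}=2+r+O(\eps^3).$$
These operators commute with each other, and with $m$, up to relative errors $O(\eps^3)$. Also $N^{-1/2}=r\eps^4$. By~\eqref{step} and induction, $m^{-|\sigma|}L_\sigma$ therefore preserves $\F$. Modulo $\eps^3$ it is the matching polynomial of $\sigma$ with vertex weights $m^{-1}D_i$ and edge weights $2+r$. This gives the claim about $\uu$.

Now give the two sides of axis $i$ the weight $\xi(1+\eta_i)$, and every edge the weight $1$. Deleting two parallel sides from $\Sigma$ leaves the polynomial $\sM_{d-1}$, and deleting two adjacent sides leaves $\sM_{d-1}-\sM_{d-2}$. So, if $\sum_i\eta_i=O(|\eta|^2)$, the matching polynomial of $\Sigma$ equals
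$$\xi\sM_d'(\xi)\Big(\frac1d\sum_i\eta_i-\chi\sum_i\eta_i^2\Big)+O(|\eta|^3).$$
Since $\sum_i\nabla_i=0$, it follows from~\eqref{F0} that
$$m^{-2d}(L-E'')=b(r)\eps^2\HH+O(\eps^3),$$
with $b$ analytic and positive. The terms $E'_\tau$ first appear at order $\eps^8$.

Write $P=\sum_j\eps^jP_j$, and allow odd indices in the $\mu_j$ for the moment. The equation at order $\eps^{j+2}$ has the form $\HH(P_j\varphi)+\mu_{j+2}\varphi=Q_j\varphi$, where the polynomial $Q_j$ is determined by the earlier terms. We have
$$\varphi^{-1}\HH\varphi=\frac{\chi}{\mu_0}\big(2\Omega\,Y\cdot\nabla-\Delta\big),$$
which is triangular with respect to the degree. So there is a unique solution with $P_j(0)=0$, and it is analytic in $(r,\nu)$. Everything is invariant under $(\eps,Y)\mapsto(-\eps,-Y)$, so $\mu_j=0$ for odd $j$. Truncating the series and applying Taylor's theorem in $\eps$ completes the proof.
\end{proof}

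Note that $|(\log\Psi)'|\le C/N$ on $[t_-,t_+]$, since $\mu_4$ depends only on $d$.

\section{The probability of growth}\label{growsec}

Our aim in this section is to show that $H$ is very nearly a multiple of $\tilde H$. Put $\Lambda_1=\log\log(1/q)$.

\begin{prop}\label{growth}
Given $K$, let $J$ be sufficiently large. There is $\alpha=\alpha(q)>0$ such that
$$\big|\Phi_\infty H-\alpha\tilde H\big|\;\le\;\Lambda^{-K}\alpha\Psi\Phi$$
at all points of $\D$ with $z\le1$ or $\Lambda\ge\Lambda_1^2$. Moreover $q^C\le\alpha\Psi\le q^{-C}$ on $\D$, and $\Lambda^{-C}\le\alpha\Psi\le\Lambda^C$ if $z\ge1$ and $\Lambda\ge\Lambda_1^2$.
\end{prop}

The \emph{boundary} of a set $\D'\subset\D$ consists of the points outside $\D'$ that occur in the equations~\eqref{system} for points of $\D'$. Our first tool is a maximum principle.

\begin{lemma}\label{maxp}
There is a constant $C_1$ with the following property. Let $B(t)>0$ satisfy $(\log B)'\le-C_1/N$, and put $\psi=B\cdot(\uu+\eps^2)$. If $\ff\ge0$ satisfies $\ff\le(\A+|\E|)\ff+\psi/N$ on $\D'$, and $\ff\le\psi$ on the boundary, then $\ff\le\psi$ on $\D'$.

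Furthermore, if $B_1(t)=\exp(C_1\int_t^{t_+}N^{-1})$, then $\psi^-=(\uu-\eps^2)/B_1$ satisfies $\A\psi^-\ge\psi^-$ on $\D$.
\end{lemma}

\begin{proof}
The function $\varphi+\eps^2$ changes by a factor $1+o(1)$ under bounded shifts. So by Lemmas~\ref{rows} and~\ref{wkb}, both $\A\uu-\uu$ and $|\E||\uu|$ are $O((\varphi+\eps^2)/N)$. Since $\eps^2\omega=1/N$, the bound~\eqref{rowsum} shows that $(\A+|\E|)\eps^2-\eps^2$ is at most $C/N$ everywhere, and at most $-c/N$ where $|Y|\ge C$. Hence
$$(\A+|\E|)(\uu+\eps^2)\le(1+C/N)(\uu+\eps^2).$$
Apart from entries of total weight $o(1)$, each entry increases $t$ by at least $1/d$. Thus $(\A+|\E|)\psi\le(1-1/N)\psi$ if $C_1$ is large. The first claim follows by considering a point at which $\ff/\psi$ is largest.

For the second claim, compare $B_1\A\psi^-$ with $\uu-\eps^2$. Where $\varphi\ge2\eps^2$, the increase of $1/B_1$ gains $cC_1\varphi/N$, which exceeds the errors above. Elsewhere all errors are $O(C_1\eps^2/N)$, and the term $-\eps^2$ gains $c/N$.
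\end{proof}

Note that $B_1\le q^{-C}$ on $\D$, and that $B_1\le\Lambda^C$ if $z\ge1$. Our second tool says that solutions forget their boundary values. Let $\eta>0$ be a small constant.

\begin{lemma}\label{mix}
There is a constant $T$ with the following property. Let $t_1$ be an integer at which $z\ge1$ and $\Lambda_1\le\Lambda\le q^{-\eta}$, and let $t_2=t_1+(T+o(1))/\omega(t_1)$. Suppose that $\ff$ satisfies~\eqref{system} on $\D\cap\{t_1\le t<t_2\}$ with $|\bs|\le\eps\omega$, and that $|\ff|\le1$ on the boundary. Then $|\ff|\le C$, and $|\ff-\beta\uu|\le1/3$ where $t-t_1=O_k(1)$. Here $\beta$ is the value of $\ff$ at $t_1\1$ and a label with $\sigma=\emptyset$.
\end{lemma}

\begin{proof}
Put $s=\omega(t_1)(t-t_1)$. By~\eqref{rowsum}, the argument of Lemma~\ref{maxp} with $\psi=e^{C(T-s)}$ gives $|\ff|\le Ce^{C(T-s)}$. Fix $T$ and take any sequence of such $\ff$, with $q\to0$. We identify its subsequential limits. Note that $\nu\to0$ and $r=o(\eps^2)$, and that $m$ varies by a factor $1+O(\eps^2)$. In this paragraph and the next two, constants may depend on $T$ and on a bound for $|Y|$.

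While $Y$ is bounded we may use $F_0$ in place of $F$, which changes $\ff$ by a factor $1+o(1)$. Dividing $\A$ by its row sums defines a Markov chain. By~\eqref{rowfine} and~\eqref{F0}, the row sums are $1-\omega(\hat V_i(Y)+\mu_2)+o(\omega)$, and $\E\ff+\bs=o(\omega)$. Stop the chain at any time before it leaves our region; this takes $O(1/\omega)$ steps on average. Then, up to $o(1)$, $\ff$ equals the expectation of its final value times the product of the row sums along the path.

The chain moves in runs. With label $(\sigma,i)$ it increases $a_i$ by $1$, or with probability $O(r)$ by $2$, until the label changes. This happens with probability $(1+O(\eps^2))\mu_0m$ at each step, and comes with a bounded displacement. Given the past, a run and the next label are therefore within $O(\eps^2)$, in total variation, of a geometric length with mean $1/(\mu_0m)$ and an independent step of a fixed chain on labels. (Mark the sites independently with probability $\mu_0m$; the first mark is skipped with probability $O(r)$.) The mean length is also correct up to a factor $1+O(\eps^2)$. The fixed chain follows the terms of~\eqref{match}, and then chooses the new side uniformly. It is invariant under the symmetries of the cube, and it is irreducible because $\Sigma$ is connected.

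A unit of $s$ corresponds to about $\eps^{-2}$ runs, and a unit of $Y$ to a distance $1/(m\eps)$. Consider two starting points within distance $\delta/(m\eps)$ of each other. Run each until it reaches a given label, and then make $\lceil\delta\eps^{-2}\rceil$ further runs. At a cost $O(\delta)$ we may use geometric lengths and a common sequence of labels. The bounded displacements total $O(\eps^{-2})=o(1/(m\eps))$. With high probability each coordinate receives at least $c\delta\eps^{-2}$ geometric increments, so the final positions can be coupled with probability $1-O(\sqrt\delta)-o(1)$. Hence $\ff$ is asymptotically equicontinuous in $Y$, and asymptotically independent of the label.

By the invariance principle for additive functionals of a finite Markov chain, $Y$ converges to an isotropic Brownian motion in the time $s$, and each axis is used equally often. The errors $O(\eps^2)$ per run produce a total drift $O(\eps)$ in $Y$, which is negligible. Thus, along a subsequence, $\ff$ converges locally uniformly on $0\le s\le T-1$ to a bounded function $f(s,Y)$. By the Feynman--Kac formula,
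$$\partial_sf=-b\Delta f+d\big(\hat V|Y|^2+\mu_2\big)f$$
for some constant $b$, where the coefficients are evaluated at $r=0$. This applies in particular to the normalized vector of $\tilde H$, whose limit is $\varphi$. Hence $b=d\chi/\mu_0$, and $f(s)=e^{-d(T-1-s)\HH}f(T-1)$.

We have $|f(T-1)|\le C$, independently of $T$. By Mehler's formula, $f(0)$ is therefore uniformly within $Ce^{-cT}$ of a multiple of $\varphi$, and $f\to0$ as $|Y|\to\infty$, uniformly for $s\le1$. Finally, the row sums are at most $1-c\omega M^2$ where $|Y|\ge M$, for large $M$. So at $s=o(1)$ and $|Y|\ge M$, the value of $|\ff|$ is at most its maximum over $|Y|=M+o(1)$ and $s\le1$, plus $Ce^{CT-cM^2}+o(1)$. The convergence at $s=0$ is thus uniform in $Y$, and the lemma follows on taking $T$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{growth}]
Let $\hh$ be the vector of $\Phi_\infty H$. It satisfies~\eqref{system} with $\bs=0$. By Lemma~\ref{rec}, $0\le L_\sigma H\le Cr^{2|\sigma|}$, and so $0\le\hh\le C\Lambda^d\Phi_\infty/\Phi$. By~\eqref{outside}, on the boundary of $\D$ we have $\hh\le e^{-c\Lambda}$ where $\spr(\a)>C_0$, and $\hh\le e^{C\Lambda_0}$ where $t>t_+$. Lemma~\ref{maxp} gives
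\begin{equation}\label{upper}
\hh\le e^{C\Lambda_0}B_1\cdot(\uu+\eps^2)\qquad\text{on }\D.
\end{equation}

We claim that $\hh\ge e^{-C\Lambda_0}$ at boundary points with $|y|\le c$. Condition on the event that $A$ contains no $\sigma$-trigger, which has probability at least $cr^{2|\sigma|}$. Order the sides cyclically so that consecutive sides are adjacent. Starting from a side not in $\sigma$, extend each in turn by $\lceil N(t_+)\rceil$ layers, and continue for ever. Only boundedly many layers are affected by the conditioning, and each of these still has $c/q$ unconditioned sites. Each round increases every $z_i$ by at least $c$. So by~\eqref{cross} we succeed with probability at least $e^{-C\Lambda_0}$. Since $\Phi\le e^{C\Lambda_0}\Phi_\infty$ at these points, the claim follows.

Thus $e^{-C\Lambda_0}\psi^--\hh\le0$ on the boundary. Consider the range $z\ge1$, $\Lambda\le q^{-\eta}$, in which $r\le q^{1/(3d)}$. We apply Lemma~\ref{maxp} to the positive part of this difference, bounding $\E\hh$ by Lemma~\ref{rows} and~\eqref{upper}. The positive part turns out to be at most $q^{1/(3d)}e^{C\Lambda_0}B_1$. If $\eta$ is small, we conclude that
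\begin{equation}\label{twosided}
\hh\le\Lambda^C\quad\text{and}\quad\hh(t\1)\ge\Lambda^{-C}\qquad\text{if }z\ge1\text{ and }\Lambda_1\le\Lambda\le q^{-\eta}.
\end{equation}

Divide this range by integers $t_0>t_1>\cdots$, spaced as in Lemma~\ref{mix}. Choose $\alpha_j$ so that $\hh-\alpha_j\Psi\uu$ vanishes at $t_j\1$ for $\sigma=\emptyset$. Let $\gamma_j$ be the maximum of $|\hh-\alpha_j\Psi\uu|$ over the boundary points of $\D\cap\{t<t_j\}$ with $t\ge t_j$. By~\eqref{twosided} we have $\Lambda^{-C}\le\alpha_j\Psi(t_j)\le\Lambda^C$. Lemmas~\ref{wkb} and~\ref{mix} give
$$\gamma_{j+1}\le\tfrac12\gamma_j+\Lambda^C\eps^J\qquad\text{and}\qquad|\alpha_{j+1}-\alpha_j|\,\Psi(t_j)\le C\gamma_j+\Lambda^C\eps^J.$$
It takes of order $\Lambda^{1/4}$ steps to double $\Lambda$, and meanwhile $\Psi$ changes by a bounded factor. Hence $\gamma_j\le\Lambda^C\eps^J$ once $\Lambda\ge\Lambda_1^2/2$. Let $\alpha$ be the last of the $\alpha_j$. Summing the differences shows that $\alpha_j=\alpha(1+O(\Lambda^C\eps^J))$. This proves the proposition in this range, where we use the bound $|\ff|\le C$ of Lemma~\ref{mix} between consecutive $t_j$. It also gives all the claimed bounds on $\alpha\Psi$, since $|(\log\Psi)'|\le C/N$.

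It remains to treat smaller $t$. While $\Lambda\ge q^{-\eta}/2$, apply Lemma~\ref{maxp} to $|\hh-\alpha\Psi\uu|$ with $B=q^{\eta J/8-C}B_1$. This suffices if $J$ is large. Finally, let $z$ be less than a small constant, so that $(\log\Lambda)'\ge c/N$. We may assume that $K$ is large, and then we can apply Lemma~\ref{maxp} with $B=\alpha\Psi\Lambda^{-K-1}$.
\end{proof}

We also need a bound that holds for all shapes. Put $\hat\Phi=\min\{\Phi,\Phi_\infty\}$. Call a box \emph{exceptional} if $a_{\min}<t_-$ and $\spr(\a)\le C_0$. Such a box has $\phi=O(\ell)$.

\begin{lemma}\label{green}
If $S$ is not exceptional, then $H(S)\le q^{-C}\hat\Phi(S)/\Phi_\infty$, and $\G(S,R)\le|R|^C\hat\Phi(S)/\hat\Phi(R)$ for every box $R$. If $S$ is exceptional, then $H(S)\le q^{-Ct_-}\Phi(S)/\Phi_\infty$.
\end{lemma}

\begin{proof}
Suppose that $S$ is neither exceptional nor in $\D$. Then $|S|\ge c\ell$, and $\hat\Phi(S)\ge q\Phi_\infty$ by~\eqref{outside}. So the trivial bounds $H\le1$ and $\G(S,R)\le|R|$ suffice. They also suffice if $\Phi(S)\ge\Phi_\infty$.

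For $S\in\D$, the bound on $H$ is~\eqref{upper}. For $\G$, apply Lemma~\ref{maxp} to the absolute value of the vector of $\G(\cdot,R)$, with $B$ a multiple of $B_1$. The source is supported at $R$, and is at most $|R|^C/\Phi(R)$. The boundary values vanish unless $|R|\ge c\ell$, and are at most $|R|^C/\Phi_\infty$. Between $S$ and any of these points, $B_1\cdot(\uu+\eps^2)$ changes by a factor of at most $|R|^C$. This gives the bound on $\G$.

For the last claim, enlarge the short sides of $S$ to length $t_-$, and use~\eqref{mono} and $V_i\ge0$.
\end{proof}

\section{Seeds and merging boxes}\label{seedsec}

We now return to the unrestricted process, and express its nucleation rate in terms of $H$. The main point is that two large boxes rarely merge. Call a box \emph{thin} if $\uz\le\delta\hat z$, where $\delta$ is a small constant. Put $l_0=C_2\log(1/q)$, where $C_2$ is a large constant.

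\begin{lemma}\label{merge}
The constants $\delta$, $\theta$ and $C_2$ can be chosen so that the following holds. Let $S_1$ and $S_2$ be boxes, of size at most a fixed power of $1/q$, at distance at most $j+2$, where $0\le j\le2k$. Write $\phi_i=\phi(S_i)$, and suppose that $\phi_1\ge\max\{\phi_2,l_0\}$. Put $S=S_1\vee S_2$ and $n_1=\min\{\phi_1,\ell\}$.
\begin{enumerate}
\item[$(a)$] If $S_1$ is thin, then $I(S_1)\Phi(S_1)$ and $I(S_1)I(S_2)\Phi(S)$ are at most $q^{-C(j+1)}e^{-\phi_1}$.
\item[$(b)$] Otherwise, $I(S_2)\hat\Phi(S)\le q^{-Cj}\big(n_1^{-\phi_2/5}+e^{-\sqrt{n_1}}\big)\hat\Phi(S_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
No constant in this proof depends on $\theta$. Write $\uz_i=\uz(S_i)$ and $\hat z_1=\hat z(S_1)$. We have $\uz_i\le\uz(S)\le\hat z(S)$ and $\phi(S)\le\phi_1+\phi_2+j$. By Lemmas~\ref{basic} and~\ref{Flem}$(c)$, both quantities in $(a)$ are at most $q^{-C(j+1)}C^{\phi_1}(\uz_1/\hat z_1)^{\phi_1/4}$. This proves $(a)$ if $\delta$ is small.

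For $(b)$, note that $\hat\Phi(S)/\hat\Phi(S_1)\le C\max\{1,e^{F(S)-F(S_1)}\}$. Since $V_i\ge0$, Lemma~\ref{basic} gives
$$I(S_2)\hat\Phi(S)/\hat\Phi(S_1)\le q^{-Cj}(C\uz_2/\uz_1)^{\phi_2/2}.$$
This suffices if $\phi_2\le\sqrt{n_1}$, for then $\uz_2/\uz_1\le\delta^{-1}n_1^{-1/2}$. It also suffices if $\uz_2\le\delta\uz_1$. So assume that $\uz_2\ge\delta^2\hat z_1$.

Suppose first that $\phi_1\ge C_3\ell$, where $C_3$ is large in terms of $\delta$. Then $I(S_2)\le e^{-c_\delta\ell}$ by~\eqref{ALbound}. Also $|S_1|\ge c\delta C_3\ell^d$, and so $\hat\Phi(S_1)\ge e^{-c_\delta\ell/2}\Phi_\infty$ by Lemma~\ref{Flem}$(b)$. This is enough.

In the remaining case, all sides of $S_1$ and $S_2$ are comparable to $n_1$, with constants depending on $\delta$. We claim that
\begin{equation}\label{firstorder}
I(S_2)\le q^{-C}\exp\big(-W(S_2)+o(n_1)\big).
\end{equation}
First let $n_1\asymp\ell$. Apply~\eqref{cross} along a fine staircase approximation to the path that defines $W$. This shows that $S_2$ reaches a given surrounding cube of side $\lceil q^{-5}\rceil$ with probability at least $\exp(W(S_2)-d\lambda_1\ell-o(\ell))$. If~\eqref{firstorder} failed, then this cube would be internally spanned with probability at least $e^{-d(\lambda_1-2\beta)\ell}$, for some $\beta>0$. A cube of side $e^{(\lambda_1-\beta)\ell}$ would then be internally spanned with high probability, contradicting~\eqref{first}.

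Now let $q<q':=\beta\phi_2^{1-d}$, where $\beta>0$ is small, and let $p'$ correspond to $q'$. Every spanning set has at least $\phi_2/2$ elements, so comparing the two measures gives
$$I_p(S_2)\le(p/p')^{\phi_2/2}e^{\beta\phi_2}I_{p'}(S_2).$$
The previous case applies at $p'$. Since $g(z)=-\frac12\log z+O(\sqrt z)$, the values of $W(S_2)$ at $q$ and at $q'$ differ by $\frac12(\phi_2+d-2)\log(q'/q)+O(\sqrt\beta\,\phi_2)$. As $\beta$ is arbitrary,~\eqref{firstorder} follows.

On the boxes $S_1$ and $S$ we have $|F_1-W|\le C_\delta n_1$. Each side of $S$ is at most $j+1$ longer than the sum of the corresponding sides of $S_1$ and $S_2$. So, by Lemma~\ref{Wlem} and~\eqref{firstorder},
$$I(S_2)\hat\Phi(S)/\hat\Phi(S_1)\le q^{-C(j+1)}\exp\big(-c_\delta n_1+C_\delta\theta n_1\big).$$
Now take $\theta$ small, and then $C_2$ large.
\end{proof}

Say that $S$ is a \emph{junction} if $S=[S_1\cup S_2]$, where $S_1$ and $S_2$ are boxes that are internally spanned by disjoint subsets of $A$, with $\phi(S_1)\ge\phi(S_2)\ge k^{1/d}$.

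\begin{lemma}\label{junction}
Let $R_0\subset R$ be internally spanned boxes, with $\phi(R_0)\ge l_0$. Then either $R_0\to R$, or $S\to R$ for some junction $S$ with $\phi(S_1)\ge\phi(R_0)$.
\end{lemma}

\begin{proof}
Let $R_1$ be the largest box in $R$ that can be reached from $R_0$, and suppose that $R_1\ne R$. One of the boxes $R_2$ making up $[A\cap R\setminus R_1]$ lies within distance $2$ of $R_1$. By maximality, $R_2$ contains more than $k$ sites of $A\setminus R_1$. So $R_1\vee R_2$ is a junction of the required kind, and we repeat the argument starting from it.
\end{proof}

In the rest of this section $Q$ is a cube whose side is a fixed power of $1/q$, and $k$ is large in terms of this power.

\begin{lemma}\label{Ibound}
Every box $R\subset Q$ satisfies $I(R)\le q^{-C}|R|^C/\hat\Phi(R)$.
\end{lemma}

\begin{proof}
Call an internally spanned box a \emph{source} if it has $\phi\le2l_0$, or is thin, or is a junction with $\phi(S_1)\ge l_0$. An exceptional box, or a box obtained from one by a single move, has $\phi\le2l_0$ or is thin. So, by Lemmas~\ref{basic} and~\ref{junction}, an internally spanned box either is a source or can be reached from a source that is not exceptional. Lemma~\ref{green} gives
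$$I(R)\hat\Phi(R)\le|R|^CZ,\qquad\text{where}\quad Z=\sum_S\Pr_p(S\text{ is a source})\,\hat\Phi(S),$$
and the sum is over the boxes in $Q$, up to translation.

By Lemmas~\ref{basic} and~\ref{Flem}$(c)$, the boxes with $\phi\le2l_0$ contribute at most $q^{-C}$ to $Z$. By Lemma~\ref{merge}$(a)$ and the van den Berg--Kesten inequality~\cite{vBK}, so do the thin boxes and the junctions with $S_1$ thin. By Lemma~\ref{merge}$(b)$, the other junctions contribute at most
$$Z\sum_{\phi_1\ge l_0}\phi_1^C\big(n_1^{-k^{1/d}/5}+e^{-\sqrt{n_1}}\big)\;\le\;Z/2,$$
since $\phi_1$ is at most a fixed power of $n_1$. Hence $Z\le q^{-C}$.
\end{proof}

We define $\rho$ by a comparison of scales, as in~\cite{AL} and~\cite[Lemma~7]{GH1}. Let $P_n$ be the probability that $[n]^d$ contains an internally spanned box with $q^{-4}\le\phi\le2q^{-4}$. Suppose that $q^{-5}\le n\le\exp(q^{-3/2})$. With probability $1-O(e^{-1/q})$, every axis-parallel segment of length $q^{-3}$ in $[n]^d$ meets $A$, and then such a box reaches $[n]^d$. By Harris's inequality and Lemma~\ref{basic}, we get $I([n]^d)=(1+O(e^{-1/q}))P_n$.

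Put $l_1=\lceil\exp(\log^2q)\rceil$ and $\rho=P_{l_1}/l_1^d$. If $q^{-5}\le l\le\min\{l_1,n\}$, then $P_l\le e^{-c\ell}$ by~\eqref{ALbound}, and tiling by cubes of side $l$ gives
$$1-(1-P_l)^{\lfloor n/l\rfloor^d}\;\le\;P_n\;\le\;1-(1-P_l)^{\lceil n/l\rceil^d}+q^{-C}l^{-1}(n/l)^dP_l.$$
The last term accounts for boxes that meet two tiles. Each of these is internally spanned with probability at most $q^{-C}P_l/l^d$, as one sees by placing disjoint translates in one tile. Taking $l=l_1$ proves the first assertion of Theorem~\ref{rate}. Taking $n=l_1$ shows that, if $l\ge q^{-5}$ is a fixed power of $1/q$, then
\begin{equation}\label{rho}
I([l]^d)\le2\rho\,l^d\qquad\text{and}\qquad I([l]^d)=\big(1+O(q^{-C}/l)\big)\rho\,l^d.
\end{equation}

Now fix $M$ with $q^{-1/(200d)}\le M\le q^{-1/(60d)}$. A \emph{seed} is an internally spanned box with $M\le\phi\le2M$. For a box $R$, let $R^\sigma$ be obtained by deleting the outermost layer on each side in $\sigma$, and put
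$$\iota(R)=\sum_{\sigma\subset\Sigma}(-1)^{|\sigma|}\,\1[R^\sigma\text{ contains a seed}],\qquad\bar I(R)=\mathbb E_p\big[\iota(R)\,;\,R\text{ is internally spanned}\big].$$
Thus $\bar I(R)$ is a polynomial in $p$, and $|\bar I(R)|\le4^dI(R)$.

\begin{prop}\label{nucl}
We have $q^C\le\rho\Phi_\infty\le q^{-C}$. Given $K$, if $k$ is sufficiently large then
$$\rho\;=\;\sum_R\bar I(R)H(R)+O(q^K/\Phi_\infty),$$
where the sum is over the boxes with $M\le\phi(R)\le4dM$, up to translation.
\end{prop}

\begin{proof}
Let $Q$ have side $l\ge q^{-5}$. The event on segments above, together with Harris's inequality, shows that $\Pr_p(R\to Q)\ge(1-O(e^{-1/q}))H(R)$ if $R$ is at distance at least $q^{-4}$ from the complement of $Q$. Conversely, $\Pr_p(R\to Q)H(Q)\le H(R)$ for every $R$, and $H(Q)=1-O(e^{-1/q})$.

Let $S$ be a cube of side $t_-$. Then $I(S)\Phi(S)\ge q^C$, by considering a single smallest spanning set, and $H(S)\ge q^C\Phi(S)/\Phi_\infty$ by Proposition~\ref{growth}. With~\eqref{rho} for $l=\lceil q^{-5}\rceil$, this gives $\rho\Phi_\infty\ge q^C$.

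Now let $l$ be a large power of $1/q$. The sum of $\iota(R)$ over $R\subset Q$ telescopes to the indicator that $Q$ contains a seed. Also, $\iota(R)=0$ unless every side of $R$ is touched by a seed inside $R$. If the seeds in $Q$ intersect pairwise, then such an $R$ is internally spanned and has $\phi(R)\le4dM$. Hence
\begin{equation}\label{count}
\1[Q\text{ is internally spanned}]=\sum_{R\subset Q,\ \phi(R)\le4dM}\iota(R)\,\1[R\text{ is internally spanned and }R\to Q],
\end{equation}
unless $Q$ is internally spanned and one of the following holds.
\begin{enumerate}
\item[(i)] Some seed does not reach $Q$. By Lemma~\ref{junction}, a junction $S$ with $\phi(S_1)\ge M$ then reaches $Q$.
\item[(ii)] Every seed reaches $Q$, but two seeds $R_1,R_2$ are disjoint. Let $R_1'$ be the last box disjoint from $R_2$ in a sequence of moves from $R_1$ to $Q$. Then $R_1'$ and $R_2$ are disjoint, internally spanned and within distance $2k$, and $S=R_1'\vee R_2$ reaches $Q$.
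\end{enumerate}
In both cases, the probability for given boxes is at most $2I(S_1)I(S_2)H(S)$, where $S_1$ is the larger and $S_2$ the smaller of the two boxes that merge. By Lemmas~\ref{green},~\ref{merge} and~\ref{Ibound}, the total probability is at most
$$|Q|^C\Big(M^{-k^{1/d}/5}+q^{-C(k+t_-)}e^{-\sqrt M}\Big)\Big/\Phi_\infty.$$
If $k$ is large, this remains $O(q^K/\Phi_\infty)$ after multiplication by the bound $C|Q|^2$ on the sum in~\eqref{count}.

Take expectations in~\eqref{count}, divide by $l^d$, and use~\eqref{rho} and the first paragraph. Lemmas~\ref{green},~\ref{merge}$(a)$ and~\ref{Ibound} give $\sum_R|\bar I(R)|H(R)\le q^{-C}/\Phi_\infty$. So the boxes near the boundary of $Q$ contribute $O(q^{-C}/(l\Phi_\infty))$, and the remaining claims follow.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{proofsec}

By Propositions~\ref{growth} and~\ref{nucl}, $\rho\Phi_\infty$ is essentially the product of $\alpha$ and a sum over small boxes. We shall expand each of these factors using the following criterion.

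\begin{lemma}\label{crit}
Let $T$ be large.
\begin{enumerate}
\item[$(a)$] Let $f$ be holomorphic and $O(e^T)$ for $|s|\le1/T$, and let $B\ge e^{-T}$. Suppose that every point of $[0,T^{-3}]$ is within $T^{-5}/10$ of a point of this interval at which $|f|\le B$. Then on this interval $f$ is within $e^{-T}$ of a polynomial $P$ with $|P^{(j)}|\le3B(2T^5)^j$ for all $j\ge0$.
\item[$(b)$] Let $s^C\le\Xi(s)\le s^{-C}$ for small $s>0$, and let $K>C$ be an integer. Suppose that for each large $T$ there is a function, holomorphic and $O(e^T)$ for $|s|\le1/T$, that is within $O(T^{-20K})$ of $\Xi$ on $[T^{-10},T^{-3}]$. Then $\log\Xi(s)=b\log s+P(s)+O_\Xi(s^{K-C})$, for some integer $b$ and some polynomial $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ Let $P$ be the Taylor polynomial of $f$ of degree $\lfloor T\rfloor$. It is within $e^{-T}$ of $f$ on the interval, by Cauchy's estimates. Markov's inequality for polynomials gives $\|P'\|\le2T^5\|P\|$ in the supremum norm there. Hence $\|P\|\le2B+\|P\|/5$, and the claim follows.

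$(b)$ Put $s_0=T^{-10}$, and apply $(a)$ with $B=2s_0^{-C}$. By Taylor's theorem, $\Xi$ is within $O_K(s_0^{2K})$ on $[s_0,2s_0]$ of a polynomial whose degree is bounded independently of $s_0$. Take $s_0=s_i=(2/3)^i$. Consecutive intervals overlap, so the coefficients of $s^j$ in consecutive polynomials differ by $O_K(s_i^{2K-j})$. For $j<2K$ these coefficients converge, with error $O_K(s_i^{2K-j})$. For $j\ge2K$ they are $O_\Xi(is_i^{2K-j})$. Thus $\Xi$ is a fixed polynomial plus $O_\Xi(s^K)$. By the lower bound on $\Xi$, this polynomial has a non-zero term of degree at most $C$, and we may take logarithms.
\end{proof}

Fix $K$, and let $k$ and $J$ be large. Call a function of $q$ \emph{elementary} if it is a finite linear combination of the functions $\ell^{-j/4}$ and $\ell^{-j/4}\log q$, with $j\ge0$. We deal with the small boxes first.

\begin{lemma}\label{inner}
The function $\log(\rho\Phi_\infty/\alpha)$ is elementary, up to an error $O_K(q^{K/2-C})$.
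\end{lemma}

\begin{proof}
Put $s=\sqrt q$. For small $z$, the function $m\mu_j\eps^j$ is $t^{-1/2-j/8}$ times a convergent power series in $\sqrt z=st^{(d-1)/2}$. Its integral from $\ell$ to $t$ is $\ell^{1/2-j/8}$ times a function of $z$. Integrating term by term, we find that
$$\log\Psi=\Theta_-(q)+\psi_-(s,t),$$
where $\Theta_-$ is elementary, and $\psi_-$ is holomorphic in $s$ and $O(\log t)$ while $|s|t^{(d-1)/2}$ is small. Put $\Xi(s)=s^{d-2}\rho\Phi_\infty e^{-\Theta_-}/\alpha$. By Propositions~\ref{growth} and~\ref{nucl}, $s^C\le\Xi\le s^{-C}$.

Given $T$, take $M=T^{1/(10d)}$, and define
$$\Xi_T(s)=s^{d-2}e^{-\Theta_-}\sum_R\bar I(R)\tilde H(R),$$
where the sum is over the boxes of Proposition~\ref{nucl} with $|\a-t\1|\le M^{5/8+1/100}$. For real $s\in[T^{-10},T^{-3}]$, the cut-off $\Upsilon$ equals $1$ on these boxes, and on the others $\varphi\le\exp(-M^c)$. So Propositions~\ref{growth} and~\ref{nucl} and Lemma~\ref{Ibound} give $\Xi-\Xi_T=O(T^{-20K})$. (The exceptional boxes are negligible, by Lemmas~\ref{green} and~\ref{merge}$(a)$.)

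Since $p=1-e^{-s^2}$ and $\bar I(R)$ is divisible by $p^{\lceil\phi/2\rceil}$, the function $s^{-\phi}\bar I(R)$ is entire, and at most $\exp(CM^d)$ for $|s|\le1$. By its definition, $s^{\phi+d-2}e^{-\Theta_-}\tilde H(R)$ extends holomorphically to $|s|\le1/T$, where it is at most $\exp(CM^2)$. Now apply Lemma~\ref{crit}$(b)$.
\end{proof}

The constant $\alpha$ is determined by the boxes for which $\Lambda$ is of order one, and here the dimension matters. For $d\ge3$, define $\zeta$ by
\begin{equation}\label{zeta}
2\zeta+\frac{d-2}{d-1}\log\zeta=\log\ell.
\end{equation}

\begin{lemma}\label{outer}
If $d=2$, then $\log\alpha$ is elementary, up to an error $O_K(q^{K/2-C})$. If $d\ge3$, then $\log\alpha=b\zeta+b'\log\zeta+P(1/\zeta)+O_K(\zeta^{C-K})$, for some constants $b,b'$ and some polynomial $P$.
\end{lemma}

\begin{proof}
Put $s=\sqrt q$ if $d=2$, and $s=1/\zeta$ if $d\ge3$. Given $T$, let $M_0=T^{1/(10d)}$ and $s\in[T^{-10},T^{-3}]$. For a cube $S$ of side $t\ge\ell$, put $\hbar=qt^{d-2}$ and $M=e^{-z}/\sqrt\hbar$, so that $\Lambda\sim M^2$. We consider the cubes with $|M-M_0|\le1$. Call a quantity \emph{good} if it agrees, up to an error $e^{-M_0^3/10}$, with a function of $(s,M)$ that is holomorphic and at most $\exp(M_0^8)$ for $|s|\le1/T$ and $|M-M_0|\le1$.

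\medskip
\noindent\textbf{Step 1}: \emph{the weights.} We claim that $\log(\Phi(S)/\Phi_\infty)$ and $\log\Psi-\Theta_+$ are good, with holomorphic approximations of size $O(M_0^2)$ and $O(\log M_0)$ respectively. Here $\Theta_+$ is elementary if $d=2$, and is a linear combination of $1$, $\zeta$ and $\log\zeta$ if $d\ge3$.

Both logarithms are sums of integrals $\int\Lambda^{i/4}f(r,\nu)\,dz$, with $f$ analytic. For $\Phi/\Phi_\infty$ we have $i\in\{1,2,4\}$ and integrate over $[z,\infty)$. For $\Psi$ we have $i\le0$ and integrate over $[1,z]$. If $d=2$ then $\nu$ does not occur, and we expand in powers of $e^{-z}=sM$ and integrate term by term.

Let $d\ge3$. Then $2(z-\zeta)+\frac{d-2}{d-1}\log(z/\zeta)=-2\log M$. So $z-\zeta$ is holomorphic in $(s,M)$ and $O(\log M_0)$, and $z/\zeta$ and $1/z$ are holomorphic too. The integral with $i=0$ is a combination of $1$, $z$ and $\log z$, plus a holomorphic function of $1/z$, plus $O(e^{-z})$. If $i\ne0$, the integrand decays exponentially away from the endpoint $z$. With negligible error we may restrict to the points $z+v$ with $|v|\le M_0^3$, and set $r=0$ there. We then have $\nu=1/(z+v)$ and $\Lambda=M^2e^{-2v}(1+v/z)^{-(d-2)/(d-1)}$, which are holomorphic. This proves the claim.

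\medskip
\noindent\textbf{Step 2}: \emph{$H(S)$ is good.} Write the side lengths of larger boxes as $\b=t\1+v/\hbar$, where $v\in[0,\infty)^d$. Then
\begin{equation}\label{Ui}
U_i^2=\hbar b_i(v),\qquad\text{where}\quad b_i(v)=M^2\exp\Big(-2z\Big(\prod_{j\ne i}(1+v_j/z)-1\Big)\Big).
\end{equation}
If $S$ does not grow, then by~\eqref{mono} it reaches exactly one box from which no move is possible. The probability that a box admits no move is $L1\le\prod_{i\in\Sigma}U_i^2$. Hence
\begin{equation}\label{stuck}
1-H(S)=\sum_\b\G(S,\b)\,L1(\b).
\end{equation}
Since $\G(S,\b)\le\prod_i(1+v_i/\hbar)$, the terms with $\max_iv_i\ge M_0^3$ contribute at most $e^{-M_0^3}$.

Suppose first that $d\ge3$. Let $f(v)$ be the sum in~\eqref{stuck}, restricted to the cube $[0,M_0^3]^d$ and started from $v$ instead of from $S$. By Lemma~\ref{rec}, $Lf=L1$ in this cube, and $f=0$ beyond it. Put $\tilde f=\prod_{i\in\Sigma}\hbar^{-1}(1-x_i)f$. Then $f=\mathcal S^\Sigma\tilde f$, where $\mathcal S_i=\hbar\sum_{j\ge0}x_i^j$ and superscripts denote products over sides. We have
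\begin{equation}\label{Dform}
D_i=(1+U_ix_i)(1-x_i)+U_i^2x_i^2,\qquad\Gamma_i(1)=U_ix_i(1-x_i)+U_i^2x_i^2,
\end{equation}
and the non-empty families in~\eqref{symbols} have total weight $O_k(\hbar)$. So, in the cube,
$$\sum_{\tau\subset\Sigma}b^\tau\mathcal S^\tau\tilde f=b^\Sigma+O_k\big(\sqrt\hbar\,M_0^C(1+\|\tilde f\|_\infty)\big).$$
Drop the error term and replace each sum $\mathcal S_i$ by the corresponding integral. In the supremum norm with weight $\exp(M_0^3\sum_iv_i)$, both the sums and the integrals have norm $O(M_0^{-3})$. Also $b_i=O(M_0^2)$, even for complex $(s,M)$ in our range. The integral equation is therefore solved by a Neumann series. Its solution is holomorphic in $(s,M)$, and it and its gradient in $v$ are at most $\exp(CM_0^6)$. Comparing sums with integrals shows that it differs from $\tilde f$ by at most $\sqrt\hbar\exp(CM_0^6)$. As $\hbar\le e^{-T}$, it follows that $H(S)$ is good.

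Now suppose that $d=2$, so that $\hbar=s^2$. Let $j_0=\lceil M_0^6\rceil$, and let $w(x)$ be the probability that a binomial variable with parameters $10j_0$ and $x$ is at least $j_0$. This polynomial is divisible by $x^{j_0}$, its coefficients are at most $e^{Cj_0}$, and $w\ge1-e^{-cj_0}$ on $[1/e,1]$. So we may insert the factor $w(e^{-v_1/M_0^3})w(e^{-v_2/M_0^3})$ in~\eqref{stuck}. Write $e_\beta(v)=e^{-\beta\cdot v}$. Since $L1$ is $s^8M^8e_{(4,4)}$ times a polynomial in $p$, it remains to approximate
$$X_\beta=s^8\sum_\b\G(S,\b)e_\beta(v)\qquad\text{for }\beta_1,\beta_2\ge M_0^3.$$
By~\eqref{symbols},~\eqref{Ui} and~\eqref{Dform},
$$Le_\beta=\Pi_\beta\Big(e_\beta-\sum_{i\in\{0,\ldots,4\}^2}c_{\beta,i}\,e_{\beta+i}\Big),\qquad\Pi_\beta=(1-e^{-\beta_1s^2})^2(1-e^{-\beta_2s^2})^2.$$
For $\beta_1,\beta_2\le M_0^8$, the $c_{\beta,i}$ and $s^8/\Pi_\beta$ are holomorphic in $(s,M)$, and
$$\sum_i|c_{\beta,i}|=O_k\big(|s|M_0+M_0^2/\min\{\beta_1,\beta_2\}\big)\le1/2.$$
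The triangular matrices $\G$ and $L$ are inverse to one another, so $X_\beta=s^8/\Pi_\beta+\sum_ic_{\beta,i}X_{\beta+i}$. For real $s$ we have $X_\beta=O(1)$. Iterating $\lceil M_0^7\rceil$ times, we see that $X_\beta$ is within $O(2^{-M_0^7})$ of a bounded holomorphic function. So again $H(S)$ is good. In both cases the error is in fact $O(e^{-M_0^3})$.

\medskip
\noindent\textbf{Step 3}: \emph{conclusion.} Put $\Xi(s)=\alpha e^{\Theta_+}$. By Proposition~\ref{growth} and Step~1, we have $s^C\le\Xi\le s^{-C}$. As $\tilde H=\Phi\Psi$ on cubes, Proposition~\ref{growth} and Steps~1 and~2 give
$$\Xi(s)=\frac{H(S)\,\Phi_\infty\,e^{\Theta_+}}{\Phi(S)\Psi(t)}+O(T^{-20K})=\Xi_T(s,M)+O(T^{-20K}),$$
where $\Xi_T$ is holomorphic and bounded by $e^T$. This holds for the values of $M$ that correspond to integers $t$, and these are $O(M_0\hbar)=o(T^{-5})$ apart. Applying Lemma~\ref{crit}$(a)$ to $\Xi_T(s,M_0+\,\cdot\,)-\Xi(s)$ shows that it also holds for $M=M_0$. Now apply Lemma~\ref{crit}$(b)$.
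\end{proof}

\begin{proof}[Proof of Theorem~\ref{rate}]
The first assertion was proved in Section~\ref{seedsec}. For the second, write
$$\log\rho=-\log\Phi_\infty+\log(\rho\Phi_\infty/\alpha)+\log\alpha,$$
and apply Lemmas~\ref{inner} and~\ref{outer}. If $d=2$, this gives an expansion in the functions $q^{j/4}$ and $q^{j/4}\log q$, with error $O_K(q^{K/2-C})$.

If $d\ge3$, an elementary function is a combination of $1$ and $\log q$, up to an error $O_K(q^c)$. Iterating~\eqref{zeta} expands $\zeta$, $\log\zeta$ and $1/\zeta$ in powers of $1/\log(1/q)$, with coefficients that are polynomials in $\log\log(1/q)$. The terms that do not tend to zero are multiples of $\log(1/q)$, $\log\log(1/q)$ and $1$.

In both cases $K$ is arbitrary, and neither $\rho$ nor $C$ depends on it. Since the coefficients of an asymptotic expansion are unique, the expansions for different $K$ agree. Finally, substitute $q=p+p^2/2+\cdots$.
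\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{first}, Theorem~\ref{rate} applies at $p=p_c([n]^d,2)$. It gives $n^d\rho(p)=\log2+O_K(p^K)$ for every $K$. Hence $x=p^{1/(d-1)}$ satisfies
$$x\log n=\lambda_1-\lambda_2x^{1/2}+\lambda_3x^{3/4}+x\Big(E'(p)+\frac{\log\log2}{d}\Big)+O_K(x^K).$$
Replace $E'$ by a truncation of its expansion, and substitute repeatedly, starting from $x\sim\lambda_1/\log n$. Each substitution reduces the relative error by a factor $O((\log n)^{-1/2})$, until the truncation error is reached. This gives the stated expansion.
\end{proof}

\section{Extensions and open questions}\label{Qsec}

Lemma~\ref{crit} shows that the later coefficients in Theorem~\ref{main} exist, but does not identify them. In particular, we have not decided which of the logarithmic terms are really present.

\begin{prob}
Determine $\gamma$ and $P_0$. When $d=2$, does $\log p$ occur in the expansion of $\log\rho$ beyond the term $j=0$?
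\end{prob}

For $d\ge3$, the powers of $1/\log\log n$ come from a single source, namely the non-linearity in~\eqref{Ui}. Lemma~\ref{inner} is accurate to every power of $p$ in every dimension, and so a finer result requires only a better description of $\alpha$.

\begin{prob}
For $d\ge3$, can the series in $1/\zeta$ in Lemma~\ref{outer} be resummed so as to determine $p_c([n]^d,2)$ up to an arbitrary power of $1/\log n$?
\end{prob}

Finally, our recursion relies on closed sets being unions of well-separated boxes, which fails when three or more infected neighbours are required. Problem~2 of~\cite{GHM} asks for the second term of $p_c([n]^3,3)$, and one may ask for more.

\begin{prob}
Does $p_c([n]^3,3)$ have a complete asymptotic expansion?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AL} M.~Aizenman and J.L.~Lebowitz, Metastability effects in bootstrap percolation, \emph{J. Phys. A} \textbf{21} (1988), 3801--3813.

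\bibitem{BBDM} J.~Balogh, B.~Bollob\'as, H.~Duminil-Copin and R.~Morris, The sharp threshold for bootstrap percolation in all dimensions, \emph{Trans. Amer. Math. Soc.} \textbf{364} (2012), 2667--2701.

\bibitem{BBM} J.~Balogh, B.~Bollob\'as and R.~Morris, Bootstrap percolation in three dimensions, \emph{Ann. Probab.} \textbf{37} (2009), 1329--1380.

\bibitem{vBK} J.~van den Berg and H.~Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} \textbf{22} (1985), 556--569.

\bibitem{CLR} J.~Chalupa, P.L.~Leath and G.R.~Reich, Bootstrap percolation on a Bethe lattice, \emph{J. Phys. C} \textbf{12} (1979), L31--L35.

\bibitem{EFW} A.~Elvey Price, W.~Fang and M.~Wallner, Compacted binary trees admit a stretched exponential, \emph{J. Combin. Theory Ser. A} \textbf{177} (2021), 105306.

\bibitem{God} C.D.~Godsil, \emph{Algebraic Combinatorics}, Chapman and Hall, 1993.

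\bibitem{GH1} J.~Gravner and A.E.~Holroyd, Slow convergence in bootstrap percolation, \emph{Ann. Appl. Probab.} \textbf{18} (2008), 909--928.

\bibitem{GH2} J.~Gravner and A.E.~Holroyd, Local bootstrap percolation, \emph{Electron. J. Probab.} \textbf{14} (2009), 385--399.

\bibitem{GHM} J.~Gravner, A.E.~Holroyd and R.~Morris, A sharper threshold for bootstrap percolation in two dimensions, \emph{Probab. Theory Related Fields} \textbf{153} (2012), 1--23.

\bibitem{HMT} I.~Hartarsky, C.~Maura and A.~Teixeira, Locality for modified two-neighbour bootstrap percolation, arXiv:2612.27602.

\bibitem{HM} I.~Hartarsky and R.~Morris, The second term for two-neighbour bootstrap percolation in two dimensions, \emph{Trans. Amer. Math. Soc.} \textbf{372} (2019), 6465--6505.

\bibitem{HT} I.~Hartarsky and A.~Teixeira, Bootstrap percolation is local, arXiv:2404.07903.

\bibitem{HL} O.J.~Heilmann and E.H.~Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} \textbf{25} (1972), 190--232.

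\bibitem{Hol} A.E.~Holroyd, Sharp metastability threshold for two-dimensional bootstrap percolation, \emph{Probab. Theory Related Fields} \textbf{125} (2003), 195--224.

\bibitem{Uzz} A.J.~Uzzell, An improved upper bound for bootstrap percolation in all dimensions, \emph{Combin. Probab. Comput.} \textbf{28} (2019), 936--960.

\end{thebibliography}

\end{document}
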